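\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\Spanset}{Span}
\DeclareMathOperator{\Sq}{Sq}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
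\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Rigidity of dense divisible domains in isotropic flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Anosov groups produce many divisible domains in flag manifolds. We prove a converse in the manifold of isotropic lines of a Hermitian or symplectic form. Unless the signature satisfies a condition of Radon--Hurwitz type, every divisible domain which is dense in each light cone is the Guichard--Wienhard domain of an Anosov group. No algebraic or dynamical hypothesis is placed on the dividing group. The theorem applies to the Lorentzian Einstein universe in every odd dimension at least three, and its conclusion fails in every even dimension at least four.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Kb$ be $\Rb$, $\Cb$ or $\Hb$, and let $V$ be a right $\Kb$-vector space of dimension $p+m$ with a form $h$ of one of the following types:
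\begin{enumerate}
\item[(H)] $h$ is Hermitian of signature $(p,m)$, where $p\geq m\geq 1$, and $p>m$ if $\Kb=\Rb$;
\item[(S)] $h$ is symplectic, $\Kb$ is $\Rb$ or $\Cb$, and $p=m$.
\end{enumerate}
The isometry group $G$ of $h$ acts on the flag manifold
\begin{align*}
X=\{[v]\in\Pb(V): h(v,v)=0\}.
\end{align*}
For instance, $X$ is the Einstein universe when $G=\mathrm{O}(p,m)$, and a projective space with its contact structure in case (S). We say that a group $\Gamma\leq G$ \emph{divides} a non-empty open set $\Omega\subset X$ if it preserves $\Omega$ and acts properly discontinuously and cocompactly on it. Then $\Omega$ is a \emph{divisible domain}. We do not require it to be connected.

The main source of such domains is a construction of Guichard and Wienhard \cite{GW}. Let $\Fc$ be the space of maximal isotropic subspaces of $V$, which have dimension $m$. If $\Gamma\leq G$ is Anosov with respect to $\Fc$, with limit set $\Lambda\subset\Fc$, then $\Gamma$ acts properly discontinuously and cocompactly on
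\begin{align*}
\Omega_\Gamma=X\setminus\bigcup_{\theta\in\Lambda}\Pb(\theta).
\end{align*}
Kapovich, Leeb and Porti \cite{KLP1} developed a version of this construction for all flag manifolds.

There are also divisible domains whose groups are not Anosov:
\begin{enumerate}
\item Minkowski space, divided by a lattice of translations, is the complement of a light cone in the Lorentzian Einstein universe.
\item The bounded symmetric domains in Einstein universes are divided by lattices in products of two groups (see \cite{CG}).
\item When $m=1$ in case (H), the manifold $X$ is a sphere, and the complement of a point is divided by a parabolic group. A singly degenerate Kleinian surface group divides its domain of discontinuity in $\Pb(\Cb^2)$.
\end{enumerate}

Van Limbeek and Zimmer \cite{LZ} found that divisible domains are rigid in certain flag manifolds once they are convex and bounded in an affine chart. They pointed to the Anosov construction as the reason that rigidity fails for unbounded domains. This suggests asking whether it is the only reason.

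\begin{question}\label{q:main}
If the complement of a divisible domain is small, must the domain come from an Anosov group?
\end{question}

Example (1) indicates what ``small'' should mean. A \emph{light cone} in $X$ is a set
\begin{align*}
\Cc(W)=X\cap\Pb(W^\perp),
\end{align*}
where $W$ is an isotropic subspace of dimension $m-1$. These are the usual light cones in the Lorentzian case, and they are projective subspaces of dimension $m$ in case (S).

Example (3) shows that some signatures must be left out. We call $(\Kb,p,m)$ \emph{exceptional} if the stunted projective space $\Kb\Pb^{p+m-1}/\Kb\Pb^{p-1}$ is coreducible (see Definition~\ref{defn:exceptional}). This is a strong divisibility condition on $p$. For $\Kb=\Rb$ it implies $m\leq\rho(p)$, where $\rho(p)$ is the Radon--Hurwitz number. Our main theorem answers Question~\ref{q:main} in all other signatures.

\begin{theorem}\label{thm:main}
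Suppose that $(\Kb,p,m)$ is not exceptional and that $\Gamma\leq G$ divides $\Omega\subset X$. Then exactly one of the following holds:
\begin{enumerate}
\item $X\setminus\Omega$ contains a non-empty relatively open subset of a light cone;
\item $\Gamma$ is Anosov, in particular word hyperbolic, and $\Omega=\Omega_\Gamma$.
\end{enumerate}
\end{theorem}

Together with \cite{GW}, this classifies the divisible domains which are dense in every light cone: they are precisely the domains $\Omega_\Gamma$ of Anosov groups. Proposition~\ref{prop:exceptional} below gives the following explicit cases.

\begin{corollary}\label{cor:list}
The conclusion of Theorem~\ref{thm:main} holds when
\begin{enumerate}
\item $G=\mathrm{O}(p,m)$ and $p>m>\rho(p)$, which includes the Lorentzian Einstein universe of every odd dimension $p\geq3$;
\item $G=\mathrm{Sp}(2m,\Rb)$, $X=\Pb(\Rb^{2m})$ and $m\notin\{1,2,4,8\}$;
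\item $G=\mathrm{Sp}(2m,\Cb)$, $X=\Pb(\Cb^{2m})$ and $m\geq3$;
\item $G=\mathrm{U}(p,m)$, and either $m=2$ and $p$ is odd, or $m\geq3$ and $12\nmid p$;
\item $G=\mathrm{Sp}(p,m)$, $m\geq2$ and $6\nmid p$.
\end{enumerate}
\end{corollary}

\begin{remark}
The Lorentzian statement is sharp. In every even dimension $p\geq4$ a lattice in a Heisenberg group divides the complement of a single photon (Example~\ref{ex:heisenberg}), and then neither alternative holds.
\end{remark}

\begin{remark}
We do not assume that $\Gamma$ is hyperbolic, finitely generated or Zariski dense, that its singular values diverge, or that its limit flags are pairwise transverse. The only hypothesis is on the set $\Omega$. For example, alternative (1) is excluded if $X\setminus\Omega$ has zero $r$-dimensional Hausdorff measure, where $r$ is the dimension of a light cone. In the Lorentzian case $r=\dim X-1$.
\end{remark}

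If $\Gamma$ is known to be divergent (see Subsection~\ref{subsec:cartan}), then much less is needed from $\Omega$.

\begin{theorem}\label{thm:divergent}
Suppose that $(\Kb,p,m)$ is not exceptional and that a divergent group $\Gamma\leq G$ divides $\Omega\subset X$. If $\Omega$ meets every light cone, then $\Gamma$ is Anosov and $\Omega$ is a union of components of $\Omega_\Gamma$.
\end{theorem}

The hypothesis on $\Omega$ holds whenever $\Omega$ contains $\Pb(\theta)$ for some $\theta\in\Fc$. In the Lorentzian case it says exactly that $\Omega$ is not contained in an affine chart.

\subsection{General flag manifolds}
The following earlier results are closest to ours.
\begin{enumerate}
\item Rigidity of \emph{bounded} divisible domains has been proved in several families of flag manifolds \cite{LZ,Z,Ga}, and in the Einstein universes by Chalumeau and Galiay \cite{CG}. Such domains fall under alternative (1) of Theorem~\ref{thm:main}.
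\item Frances \cite{F} began the study of Kleinian groups acting on the Lorentzian Einstein universe. L\'arusson \cite{L} studied compact quotients of domains with small complement in complex projective space.
\item Stecker \cite{St} starts from a group which is known to be Borel Anosov and relates its cocompact domains to the balanced ideals of \cite{KLP1}. Kapovich and Leeb \cite{KL} characterize Anosov groups using cocompactness on bordifications of the whole symmetric space.
\item Kassel and Tholozan \cite{KT} proved that a group acting properly and cocompactly on a reductive \emph{homogeneous} space of corank one is, apart from a degenerate case, Anosov. Pseudo-hyperbolic space is such a space, and its double cover is a domain in an Einstein universe which is dense in every light cone. Kassel, Morita and Tholozan \cite{KMT} obstruct compact quotients of homogeneous spaces by the fiber homotopy type of a normal sphere bundle.
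\end{enumerate}
Two ideas below come from this last line of work. As in \cite{KT}, we prove linear growth of a singular value and then quote \cite{KLP2}. As in \cite{KMT}, the obstruction is the fiber homotopy type of a normal bundle. Our domains are not homogeneous, and the obstruction is put to a different use: it \emph{produces} expanding elements of $\Gamma$, in a direction that we may prescribe.

Question~\ref{q:main} makes sense in every flag manifold, and we do not answer it in that generality. The form $h$ identifies $V/\theta^\perp$ with the dual of $\theta$, and Section~\ref{sec:expansion} relies on this. In particular the proof does not treat arbitrary subgroups of $\mathrm{PGL}_n$ acting on Grassmannians, and it does not address the conjecture of \cite{LZ} on bounded domains.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
Suppose that $\Omega$ is dense in every light cone, and write $\sigma_m(g)$ for the $m$-th singular value of $g\in G$. The argument has three steps.\medskip

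\noindent\textbf{Step 1: The group is divergent.} If $\sigma_m$ stayed bounded along an infinite sequence in $\Gamma$, then two points of $\Omega$ would be dynamically related. So $\Gamma$ has a limit set $\Lambda\subset\Fc$, and $\Omega$ misses $\Pb(\theta)$ for each $\theta\in\Lambda$. At this stage two distinct elements of $\Lambda$ might intersect.\medskip

\noindent\textbf{Step 2: A topological obstruction.} Fix $\theta\in\Lambda$. Through each $x\in\Omega$ we draw a maximal isotropic subspace $\xi(\theta,x)$ transverse to $\theta$, continuously and equivariantly. We then show that for \emph{every} $x_0\in\Omega$ the set
\begin{align*}
\{x\in\Omega: x_0\subset\xi(\theta,x)\}
\end{align*}
is non-compact. If it were compact, a collapse map would show that $(\Kb,p,m)$ is exceptional. The collapse discards everything outside a compact subset of $\Omega$, so no information on the complement of $\Omega$ is needed.\medskip

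\noindent\textbf{Step 3: The group is Anosov.} By cocompactness, Step 2 gives elements of $\Gamma$ which strongly contract some vector of $\theta$. Choosing $x_0$ in a suitable light cone lets us measure this contraction against any prescribed linear functional on $\theta$. For $g\in\Gamma$ we prescribe the functional belonging to the $m$-th singular direction of $g$. This shows that $\sigma_m(g)$ can be halved by multiplying $g$ by an element of a fixed finite set. Hence $\sigma_m$ grows exponentially in the word length.\medskip

The fact that the two alternatives exclude each other is proved in Appendix~\ref{app:dense}.

\section{Preliminaries}

\subsection{Notations}
Let $d=\dim_{\Rb}\Kb$, and put
\begin{align*}
r=dp-1\ \text{ in case (H)},\qquad r=dp\ \text{ in case (S)}.
\end{align*}
Our assumptions on $(p,m)$ give
\begin{align}\label{eq:r}
d(m-1)<r.
\end{align}
The symbol $\perp$ always refers to $h$. Points of $X$ are viewed as lines in $V$. A subspace $\xi\in\Fc$ is \emph{transverse} to $\theta\in\Fc$ if $\xi\cap\theta^\perp=0$. By maximality, every isotropic vector of $\theta^\perp$ lies in $\theta$. So transversality is equivalent to $\xi\cap\theta=0$.

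Fix a decomposition $V=V_+\oplus V_0\oplus V_-$, where $V_\pm\in\Fc$ have bases $e_1,\dots,e_m$ and $f_1,\dots,f_m$ with $h(e_i,f_j)=\delta_{ij}$, and $V_0=(V_+\oplus V_-)^\perp$. In case (S) we have $V_0=0$. Let $\ip{\cdot,\cdot}$ be the inner product for which the three summands are orthogonal, the $e_i$ and $f_i$ are orthonormal, and $\ip{\cdot,\cdot}=h$ on $V_0$. Its norm satisfies $\abs{h(v,w)}\leq\abs{v}\abs{w}$. For $\theta\in\Fc$ and $v\in V$ define
\begin{align*}
\norm{v}_\theta=\max\{\abs{h(z,v)}: z\in\theta,\ \abs z=1\}.
\end{align*}
This is continuous in $(\theta,v)$ and vanishes exactly when $v\in\theta^\perp$.

\subsection{The Cartan decomposition}\label{subsec:cartan}
Every $g\in G$ can be written as $g=kal$, where $k,l\in G$ preserve $\ip{\cdot,\cdot}$ and
\begin{align*}
ae_i=\sigma_ie_i,\qquad af_i=\sigma_i^{-1}f_i,\qquad a|_{V_0}=\mathrm{Id},\qquad \sigma_1\geq\dots\geq\sigma_m\geq1.
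\end{align*}
The numbers $\sigma_i=\sigma_i(g)=\sigma_i(g^{-1})$ are the $m$ largest singular values of $g$. The others are at most $1$. If $\sigma_m(g)>1$, then $U(g)=kV_+\in\Fc$ is well defined and $U(g^{-1})=l^{-1}V_-$. For $z\in U(g)$ and $v\in V$ we have
\begin{align}\label{eq:cartan}
\abs{g^{-1}z}\leq\frac{\abs z}{\sigma_m(g)},\qquad
\operatorname{dist}(v,U(g))\leq\abs{g^{-1}v},\qquad
\abs{g^{-1}v}\geq\sigma_m(g)\norm{v}_{U(g)}.
\end{align}
The first two inequalities are immediate from the decomposition. The third follows from the first, because $h(z,v)=h(g^{-1}z,g^{-1}v)$.

A group $\Gamma\leq G$ is \emph{divergent} if $\{\gamma\in\Gamma:\sigma_m(\gamma)\leq R\}$ is finite for each $R$. Its \emph{limit set} $\Lambda\subset\Fc$ is the compact set of all limits of $U(\gamma_n)$, where the $\gamma_n\in\Gamma$ are distinct. Any neighborhood of $\Lambda$ contains $U(\gamma)$ for all but finitely many $\gamma$. By the first two inequalities in \eqref{eq:cartan}, for fixed $\gamma$ the distance from $\gamma U(\gamma_n)$ to $U(\gamma\gamma_n)$ tends to zero. So $\Lambda$ is $\Gamma$-invariant.

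\subsection{Anosov groups}
We call $\Gamma\leq G$ \emph{Anosov} if it is finitely generated and there are $c,C>0$ with
\begin{align*}
\log\sigma_m(\gamma)\geq c\abs{\gamma}_\Gamma-C\qquad\text{for all }\gamma\in\Gamma,
\end{align*}
where $\abs{\cdot}_\Gamma$ is a word length. Finite groups are allowed, with $\Lambda=\emptyset$. By the following theorem, this agrees with the usual definition.

\begin{theorem}[\cite{KLP2}, see also \cite{BPS}]\label{thm:klp}
If $\Gamma$ is Anosov in the above sense, then $\Gamma$ is word hyperbolic and is Anosov in the sense of \cite{GW} with respect to the stabilizer of an element of $\Fc$. In particular $\Lambda$ is equivariantly homeomorphic to the Gromov boundary of $\Gamma$, and distinct elements of $\Lambda$ are transverse.
\end{theorem}

\section{The manifold of isotropic lines}

\subsection{Light cones}
For $\theta\in\Fc$ let $X_\theta=X\setminus\Pb(\theta)$ and $E_\theta=\Pb(V)\setminus\Pb(\theta^\perp)$. Then $X_\theta\subset E_\theta$, and both sets project to $\Pb(V/\theta^\perp)$. Write $\pi_\theta:X_\theta\to\Pb(V/\theta^\perp)$ for the projection. If $\xi\in\Fc$ is transverse to $\theta$, then $\Pb(\xi)$ meets each fiber of $\pi_\theta$ in exactly one point.

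\begin{lemma}\label{lem:cones}
Let $\theta\in\Fc$.
\begin{enumerate}
\item The fibers of $\pi_\theta$ are the sets $\Cc(W)\setminus\Pb(\theta)$, where $W$ is a hyperplane of $\theta$. Each is homeomorphic to $\Rb^r$.
\item For such $W$, the set $\Cc(W)\setminus\Pb(W)$ is an $r$-manifold, and $\Cc(W)\setminus\Pb(\theta)$ is dense in $\Cc(W)$.
\item In case (S), $X_\theta=E_\theta$. In case (H), there is a homeomorphism $X_\theta\times\Rb\to E_\theta$ which commutes with the projections to $\Pb(V/\theta^\perp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\theta=V_-$.

(1) The lines in $V/\theta^\perp$ are the spaces $W^\perp/\theta^\perp$, which gives the first claim. The fiber over the class of $v\in V_+\setminus\{0\}$ consists of the isotropic lines $[v+z_0+z_-]$ with $z_0\in V_0$ and $z_-\in V_-$. In case (S) this is a copy of $V_-$. In case (H) it is defined by $2\operatorname{Re}h(v,z_-)=-\abs{z_0}^2$, so it is a graph over a real hyperplane of $V_0\oplus V_-$.

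(2) The isotropic lines of $W^\perp/W$ form a sphere of dimension $r-d(m-1)$, and $\Cc(W)\setminus\Pb(W)$ is a bundle over this sphere with fiber $\Kb^{m-1}$. It is dense in $\Cc(W)$, since $w+\epsilon y$ is isotropic whenever $w\in W$ and $y\in W^\perp$ is isotropic. By \eqref{eq:r}, it remains dense after $\Pb(\theta)$ is removed.

(3) Only case (H) needs an argument. Let $j:V_+\to V_-$ be linear with $je_i=f_i$. For $v\in V_+\setminus\{0\}$ and $z\in\theta^\perp$ put
\begin{align*}
s_t[v+z]=\left[v+z+\tfrac t2\,jv\right],\qquad \tau[v+z]=\frac{h(v+z,v+z)}{\abs v^2}.
\end{align*}
Then $(s_t)_{t\in\Rb}$ is a flow on $E_\theta$ which preserves the fibers, $\tau\circ s_t=\tau+t$, and $X_\theta=\tau^{-1}(0)$. So $(x,t)\mapsto s_tx$ is the required map.
\end{proof}

\subsection{Exceptional signatures}
The one-point compactification of $E_\theta$ is
\begin{align*}
E_\theta^+=\Pb(V)/\Pb(\theta^\perp)=\Kb\Pb^{p+m-1}/\Kb\Pb^{p-1}.
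\end{align*}
The compactification of any one fiber can be taken as its bottom cell $\Kb\Pb^p/\Kb\Pb^{p-1}=S^{dp}$.

\begin{definition}\label{defn:exceptional}
The triple $(\Kb,p,m)$ is \emph{exceptional} if $\Kb\Pb^{p+m-1}/\Kb\Pb^{p-1}$ is \emph{coreducible}, that is, if it admits a continuous map to $S^{dp}$ which has degree $\pm1$ on the bottom cell.
\end{definition}

Coreducibility was studied by Atiyah \cite{At} in connection with fiber homotopy triviality of sphere bundles. Every triple with $m=1$ is exceptional. Recall that $\rho(p)=8a+2^b$ if $p$ is an odd multiple of $2^{4a+b}$ and $0\leq b\leq3$.

\begin{proposition}\label{prop:exceptional}
Suppose that $(\Kb,p,m)$ is exceptional.
\begin{enumerate}
\item If $\Kb=\Rb$, then $m\leq\rho(p)$.
\item If $\Kb=\Cb$ or $\Hb$, then $\binom pj$ is even for $1\leq j\leq m-1$.
\item If $\Kb=\Cb$ and $m\geq3$, or if $\Kb=\Hb$ and $m\geq2$, then $3\mid p$.
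\end{enumerate}
\end{proposition}

\begin{proof}
Adams \cite[Theorem 1.2]{Ad} proved that $\Rb\Pb^{p+\rho(p)}/\Rb\Pb^{p-1}$ is not coreducible. If $m>\rho(p)$, this space is a subcomplex of ours containing the bottom cell, and (1) follows.

Now let $\Kb=\Cb$ or $\Hb$, and let $u$ generate $H^d(\Kb\Pb^\infty)$. The reduced cohomology of the stunted space has basis $u^p,\dots,u^{p+m-1}$. Since $\pm u^p$ is pulled back from a sphere, every Steenrod operation of positive degree annihilates it. Modulo $2$ we have $\Sq^{dj}u^p=\binom pju^{p+j}$, which gives (2). Modulo $3$ we have $P^1u^p=pu^{p+2}$ if $\Kb=\Cb$, and $P^1u^p=\pm pu^{p+1}$ if $\Kb=\Hb$. This gives (3).
\end{proof}

Corollary~\ref{cor:list} follows from Theorem~\ref{thm:main} and this proposition. For item (2) of the corollary, note that $m\leq\rho(m)$ only when $m\in\{1,2,4,8\}$. For item (3), note that if $\binom mj$ is even for all $1\leq j\leq m-1$, then $m$ is a power of $2$ and so $3\nmid m$. For item (4), note that $4\mid p$ if $p$ and $\binom p2$ are both even.

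\subsection{An exceptional example}

\begin{example}\label{ex:heisenberg}
Let $n\geq2$, and let $h$ be the real part of a Hermitian form of signature $(n,1)$ on $\Cb^{n+1}$. Then $(p,m)=(2n,2)$, and $X$ is a circle bundle over the boundary sphere of complex hyperbolic $n$-space. Let $\theta$ be an isotropic complex line. The unipotent radical of its stabilizer in $\mathrm{U}(n,1)$ is a Heisenberg group, which acts simply transitively on the complement of $\theta$ in that sphere. So a cocompact lattice $\Gamma$ in it divides $X_\theta$. This domain is dense in every light cone, but $\Gamma$ is not word hyperbolic.
\end{example}

\part{The group is divergent}

\section{Dynamics near the boundary}

A point $x\in X$ is \emph{dynamically related} to $y\in X$ under a sequence $g_n\in G$ if, along a subsequence, there are $x_n\to x$ in $X$ with $g_nx_n\to y$. A group acts properly discontinuously on an invariant open set exactly when no two points of that set, equal or not, are related under a sequence of distinct elements.

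If $g_n=k_na_nl_n$ with $k_n\to k$ and $l_n\to l$, and $x$ is related to $y$ under $a_n$, then $l^{-1}x$ is related to $ky$ under $g_n$. So it is enough to understand diagonal sequences. The next lemma is of a standard kind (compare \cite{F,KLP1}).

\begin{lemma}\label{lem:dynamics}
Let $a_n$ be diagonal as in Subsection~\ref{subsec:cartan}, and let $1\leq j\leq m$. Suppose that $\sigma_i(a_n)\to\infty$ for $i\leq j$ and that $\sigma_i(a_n)$ converges for $j<i\leq m$. Put
\begin{align*}
T_+=\Spanset(e_1,\dots,e_j),\quad T_-=\Spanset(f_1,\dots,f_j),\quad T_0=(T_+\oplus T_-)^\perp,
\end{align*}
and let $a=\lim a_n|_{T_0}$.
\begin{enumerate}
\item If $j<m$, $v_0\in T_0$ is non-zero and isotropic, and $v_\pm\in T_\pm$, then $[v_0+v_-]$ is related to $[v_++av_0]$.
\item If $j=m$ and $y\in\Pb(V_+)$, then there is a hyperplane $W\subset V_-$ such that every point of $\Cc(W)\setminus\Pb(V_-)$ is related to $y$.
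\item If $j=m$ and $x$ is related to $y$, then $x\in\Pb(V_-)$ or $y\in\Pb(V_+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $w_n=a_n^{-1}v_++v_0+v_-+\epsilon_n$, where $\epsilon_n\in T_0$ tends to $0$ and is chosen to make $w_n$ isotropic. In case (S) we take $\epsilon_n=0$. In case (H) such a choice exists because $a_n^{-1}v_+\to0$ and the real function $v\mapsto h(v,v)$ on $T_0$ is a submersion at $v_0$. Then $w_n\to v_0+v_-$ and $a_nw_n\to v_++av_0$.

(2) Write $y=[v_+]$ and $t_n=\abs{a_n^{-1}v_+}$, so $t_n\to0$. After passing to a subsequence, $t_n^{-1}a_n^{-1}v_+$ converges to a unit vector $v\in V_+$. Let $W=V_-\cap v^\perp$. A point of $\Cc(W)\setminus\Pb(V_-)$ has the form $[v+z]$ with $z\in V_0\oplus V_-$. Let
\begin{align*}
w_n=t_n^{-1}a_n^{-1}v_++z+\epsilon_n,
\end{align*}
where $\epsilon_n\in V_-$ tends to $0$ and makes $w_n$ isotropic. In case (H) this is possible because $\operatorname{Re}h(v,\cdot)$ does not vanish on $V_-$. Then $w_n\to v+z$. Since $a_n$ has norm at most $1$ on $V_0\oplus V_-$, we also have $t_na_nw_n\to v_+$.

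(3) Suppose that $x=[w]\notin\Pb(V_-)$ and $w_n\to w$. The $V_+$-component of $w$ is non-zero. So the $V_+$-component of $a_nw_n$ tends to infinity, while its other components stay bounded.
\end{proof}

\begin{proposition}\label{prop:divergent}
Suppose that $\Gamma\leq G$ acts properly discontinuously on an open set $\Omega\subset X$ which is dense in every light cone. Then $\Gamma$ is divergent.
\end{proposition}

\begin{proof}
Suppose that $\gamma_n=k_na_nl_n$ are distinct elements of $\Gamma$ with $\sigma_m(\gamma_n)$ bounded. The group $\Gamma$ is discrete, so $\sigma_1(\gamma_n)\to\infty$. After passing to a subsequence, $k_n\to k$, $l_n\to l$, and Lemma~\ref{lem:dynamics} applies with some $j<m$. Let $Q\neq\emptyset$ be the set of isotropic lines in $T_0$, and consider its open subsets
\begin{align*}
Q_-&=\{[v_0]\in Q: l^{-1}[v_0+v_-]\in\Omega\text{ for some }v_-\in T_-\},\\
Q_+&=\{[v_0]\in Q: k[v_++v_0]\in\Omega\text{ for some }v_+\in T_+\}.
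\end{align*}
We claim that both are dense. Given $[v_0]\in Q$, choose an element of $\Fc$ containing $T_-$ and $v_0$, and let $W$ be a hyperplane of it which contains $T_-$. Then
\begin{align*}
[v_0]\in\Cc(W)\subset\Pb(T_-^\perp)=\Pb(T_0\oplus T_-).
\end{align*}
Since $l\Omega$ is dense in $\Cc(W)$, the point $[v_0]$ lies in the closure of $Q_-$. The same argument applies to $Q_+$.

Thus $aQ_-\cap Q_+\neq\emptyset$. By Lemma~\ref{lem:dynamics}(1), two points of $\Omega$ are related under $\gamma_n$, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:domain}
Let $\Gamma\leq G$ be divergent, and define $\Omega_\Gamma$ from its limit set as in the introduction. If $\Gamma$ divides an open set $\Omega$ which meets every light cone, then $\Omega$ is a union of components of $\Omega_\Gamma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cones}(2), the open set $\Omega$ meets $\Cc(W)\setminus\Pb(\theta)$ whenever $\theta\in\Fc$ and $W$ is a hyperplane of $\theta$. So, by Lemma~\ref{lem:dynamics}(2), each point of $X\setminus\Omega_\Gamma$ is related to a point of $\Omega$ under a sequence of distinct elements of $\Gamma$. Hence $\Omega\subset\Omega_\Gamma$.

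By Lemma~\ref{lem:dynamics}(3), $\Gamma$ acts properly discontinuously on $\Omega_\Gamma$. Write $\Omega=\Gamma\cdot D$ with $D$ compact. The translates of $D$ form a locally finite family in $\Omega_\Gamma$, so $\Omega$ is closed in $\Omega_\Gamma$ as well as open.
\end{proof}

\part{A topological obstruction}

\section{Fields of isotropic subspaces}

\subsection{The obstruction}
No group is involved in the next result.

\begin{theorem}\label{thm:obstruction}
Let $\theta\in\Fc$, let $\Omega\subset X_\theta$ be open, and let $\xi:\Omega\to\Fc$ be a continuous map such that each $\xi(x)$ contains $x$ and is transverse to $\theta$. If the set
\begin{align*}
S=\{x\in\Omega: x_0\subset\xi(x)\}
\end{align*}
is compact for some $x_0\in\Omega$, then $(\Kb,p,m)$ is exceptional.
\end{theorem}

\begin{proof}
Let $A$ be the fiber of $\pi_\theta$ through $x_0$. Using Lemma~\ref{lem:cones}(1), identify $A$ with $\Rb^r$ so that $x_0$ is the origin. For $x\in\Omega$ let $f(x)$ be the unique point of $\Pb(\xi(x))\cap A$. Then $f:\Omega\to\Rb^r$ is continuous and $f^{-1}(0)=S$. Since $x\subset\xi(x)$, the map $f$ is the identity on $\Omega\cap A$.

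Choose an open neighborhood $O$ of $S$ whose closure is a compact subset of $\Omega$. There is $\epsilon>0$ with $\abs f\geq\epsilon$ on $\partial O$. Define
\begin{align*}
F:X_\theta^+\longrightarrow\Rb^r/\{y:\abs y\geq\epsilon\}=S^r
\end{align*}
to be $f$ on $O$ and the base point elsewhere. This map is continuous. On the sphere $A^+$, the only preimage of $0$ is $x_0$, and $F$ is the identity near $x_0$. So $F|_{A^+}$ has degree $\pm1$.

In case (S) we have $X_\theta=E_\theta$ and $r=dp$, so $F$ shows that $E_\theta^+$ is coreducible. In case (H), Lemma~\ref{lem:cones}(3) identifies $E_\theta^+$ with the suspension of $X_\theta^+$, and its bottom cell with the suspension of $A^+$. Then the suspension of $F$ is the required map to $S^{r+1}=S^{dp}$.
\end{proof}

\subsection{Constructing an equivariant field}

\begin{proposition}\label{prop:field}
Suppose that $\Gamma$ divides $\Omega$, and that $\Lambda\subset\Fc$ is a $\Gamma$-invariant set with $\Pb(\theta)\cap\Omega=\emptyset$ for all $\theta\in\Lambda$. Then there is a continuous $\Gamma$-equivariant map $\xi:\Lambda\times\Omega\to\Fc$ such that each $\xi(\theta,x)$ contains $x$ and is transverse to $\theta$.
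\end{proposition}

\begin{proof}
We first attach a subspace $\xi(b,\theta,x)$ to an inner product $b$ on $V$, a subspace $\theta\in\Fc$ and a point $x\in X_\theta$.

Let $B$ be the $b$-orthogonal complement of $\theta^\perp$. The form $h$ pairs $\theta$ and $B$ perfectly, so there is a unique linear map $c:B\to\theta$ with
\begin{align*}
h(cu,w)=-\tfrac12h(u,w)\qquad\text{for all }u,w\in B.
\end{align*}
Then also $h(u,cw)=-\frac12h(u,w)$, so the graph of $c$ is isotropic. Let $[v]\in\Pb(B)$ be the projection of $x$ along $\theta^\perp$, and put
\begin{align*}
H=\{u+cu: u\in B,\ b(u,v)=0\},\qquad \ell=\theta\cap H^\perp.
\end{align*}
Then $H$ has dimension $m-1$, $\ell$ is a line, and $H\oplus\ell\in\Fc$. The line $\ell$ is not orthogonal to $v$, because the pairing of $\theta$ and $B$ is perfect. Hence it is not orthogonal to $x$. It follows that $(H\oplus\ell)\cap x^\perp$ has dimension $m-1$ and has the same image as $H$ in $V/\theta^\perp$. Therefore
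\begin{align*}
\xi(b,\theta,x)=\big((H\oplus\ell)\cap x^\perp\big)\oplus x
\end{align*}
is an isotropic subspace of dimension $m$ which maps onto $V/\theta^\perp$. So it belongs to $\Fc$, contains $x$, and is transverse to $\theta$. The construction is continuous and $G$-equivariant in $(b,\theta,x)$.

Now choose a continuous compactly supported function $\chi\geq0$ on $\Omega$ which is positive somewhere on each $\Gamma$-orbit. The inner products
\begin{align*}
b_x(u,w)=\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)\ip{\gamma^{-1}u,\gamma^{-1}w}
\end{align*}
depend continuously and equivariantly on $x\in\Omega$. Take $\xi(\theta,x)=\xi(b_x,\theta,x)$.
\end{proof}

\part{The group is Anosov}

\section{Contraction in a prescribed direction}\label{sec:expansion}

In this section $(\Kb,p,m)$ is not exceptional, and $\Gamma$ is a divergent group dividing an open set $\Omega$ which meets every light cone. By Proposition~\ref{prop:domain}, $\Omega$ misses $\Pb(\theta)$ for every $\theta\in\Lambda$.

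\begin{proposition}\label{prop:contract}
For every $\theta\in\Lambda$ and every unit vector $e\in\theta$ there are $\gamma\in\Gamma$ and $z\in\theta$ such that
\begin{align}\label{eq:contract}
4\abs{\gamma^{-1}z}<\abs{\ip{e,z}}.
\end{align}
\end{proposition}

\begin{proof}
Let $W=\{z\in\theta:\ip{e,z}=0\}$ and choose $x_0=[v]\in\Omega\cap\Cc(W)$. Since $v\notin\theta^\perp$, we can scale $v$ so that $\abs{h(e,v)}=1$. Then
\begin{align}\label{eq:functional}
\abs{h(z,v)}=\abs{\ip{e,z}}\qquad\text{for all }z\in\theta.
\end{align}

Let $\xi$ be the map from Proposition~\ref{prop:field}, and write $\Omega=\Gamma\cdot D$ with $D$ compact. By transversality and the compactness of $\Lambda\times D$, there is $\delta>0$ such that
\begin{align}\label{eq:uniform}
\norm{w}_{\theta'}\geq\delta\abs w\qquad\text{for all }\theta'\in\Lambda,\ y\in D,\ w\in\xi(\theta',y).
\end{align}

The set $\{x\in\Omega:x_0\subset\xi(\theta,x)\}$ is closed in $\Omega$, and by Theorem~\ref{thm:obstruction} it is not compact. So it contains points $\gamma_ny_n$ with $y_n\in D$ and with distinct $\gamma_n\in\Gamma$. By equivariance, $\gamma_n^{-1}v\in\xi(\gamma_n^{-1}\theta,y_n)$. Thus \eqref{eq:uniform} and \eqref{eq:cartan} give, for large $n$,
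\begin{align*}
\norm{\gamma_n^{-1}v}_{\gamma_n^{-1}\theta}\geq\delta\abs{\gamma_n^{-1}v}\geq\delta\,\sigma_m(\gamma_n)\norm{v}_{U(\gamma_n)}.
\end{align*}
The subspaces $U(\gamma_n)$ accumulate only on $\Lambda$. Moreover $\norm v_{\theta'}>0$ for every $\theta'\in\Lambda$, because $v$ is isotropic and does not lie in $\theta'$. Since $\Gamma$ is divergent, the right-hand side therefore tends to infinity. By \eqref{eq:functional} the left-hand side equals
\begin{align*}
\max_{z\in\theta\setminus\{0\}}\frac{\abs{h(\gamma_n^{-1}z,\gamma_n^{-1}v)}}{\abs{\gamma_n^{-1}z}}
=\max_{z\in\theta\setminus\{0\}}\frac{\abs{\ip{e,z}}}{\abs{\gamma_n^{-1}z}}.
\end{align*}
So we can take $\gamma=\gamma_n$ for $n$ large.
\end{proof}

The element $\gamma$ need not contract all of $\theta$, and it may expand most of $\theta$ enormously. The next proof shows that this does no harm. It is modelled on the coding of limit points by expanding elements, as in Sullivan \cite{Su}, but it uses only one direction at a time.

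\begin{proposition}\label{prop:halve}
There are finite sets $F,F_0\subset\Gamma$ such that for each $g\in\Gamma\setminus F_0$ there is $\gamma\in F$ with
\begin{align*}
\sigma_m(\gamma^{-1}g)\leq\tfrac12\sigma_m(g).
\end{align*}
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is infinite. Consider the compact space of pairs $(\theta,e)$, where $\theta\in\Fc$ and $e\in\theta$ is a unit vector. For fixed $\gamma$, the existence of $z\in\theta$ satisfying \eqref{eq:contract} is an open condition on $(\theta,e)$. So Proposition~\ref{prop:contract} gives a finite set $F\subset\Gamma$ and a neighborhood $\Nc$ of $\Lambda$ in $\Fc$ with the following property: for each pair $(\theta,e)$ with $\theta\in\Nc$, inequality \eqref{eq:contract} holds for some $\gamma\in F$ and some $z\in\theta$.

Let $M\geq1$ bound the operator norms of the $\gamma^{-1}$ with $\gamma\in F$. By divergence, all $g$ outside a finite set $F_0$ satisfy $\sigma_m(g)\geq4M$ and $U(g)\in\Nc$. Fix such an element $g=kal$. Apply the property above to the pair $(U(g),ke_m)$ to obtain $\gamma\in F$ and $z\in U(g)$, and put $w=g^{-1}z\in l^{-1}V_+$. Then
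\begin{align*}
\abs w=\abs{a^{-1}k^{-1}z}\geq\frac{\abs{\ip{ke_m,z}}}{\sigma_m(g)}>\frac{4\abs{\gamma^{-1}z}}{\sigma_m(g)},
\end{align*}
that is,
\begin{align*}
\abs{\gamma^{-1}gw}<\tfrac14\sigma_m(g)\abs w.
\end{align*}
On the subspace $l^{-1}(V_0\oplus V_-)$ the map $g$ has norm at most $1$, so $\gamma^{-1}g$ has norm at most $M$ there. This subspace is orthogonal to $w$ for $\ip{\cdot,\cdot}$. Hence $\gamma^{-1}g$ has norm at most $\frac14\sigma_m(g)+M$ on
\begin{align*}
w\Kb\oplus l^{-1}(V_0\oplus V_-),
\end{align*}
which has codimension $m-1$ in $V$. The min-max formula for singular values now gives
\begin{align*}
\sigma_m(\gamma^{-1}g)\leq\tfrac14\sigma_m(g)+M\leq\tfrac12\sigma_m(g).
\end{align*}
\end{proof}

\section{Finishing the proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:divergent}]
Let $g\in\Gamma$, and apply Proposition~\ref{prop:halve} repeatedly. Since $\sigma_m\geq1$ on $G$, we reach an element of $F_0$ after $n\leq\log_2\sigma_m(g)$ steps. Thus
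\begin{align*}
g=\gamma_1\cdots\gamma_ng_0\qquad\text{with }\gamma_i\in F\text{ and }g_0\in F_0.
\end{align*}
So $F\cup F_0$ generates $\Gamma$, and the corresponding word length satisfies
\begin{align*}
\abs g_\Gamma\leq\log_2\sigma_m(g)+1.
\end{align*}
Hence $\Gamma$ is Anosov. The statement about $\Omega$ is Proposition~\ref{prop:domain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that (1) fails, so that $\Omega$ is dense in every light cone. By Proposition~\ref{prop:divergent}, $\Gamma$ is divergent. By Theorem~\ref{thm:divergent}, $\Gamma$ is Anosov and $\Omega$ is a closed subset of $\Omega_\Gamma$. The light cones cover $X$, so $\Omega$ is dense in $X$ and therefore $\Omega=\Omega_\Gamma$. Hyperbolicity follows from Theorem~\ref{thm:klp}. Thus (2) holds.

Conversely, if (2) holds, then (1) fails by Theorem~\ref{thm:dense} below.
\end{proof}

\part{Appendix}
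\appendix

\section{Anosov domains are dense in every light cone}\label{app:dense}

\begin{theorem}\label{thm:dense}
If $(\Kb,p,m)$ is not exceptional and $\Gamma\leq G$ is Anosov, then $\Omega_\Gamma$ is dense in every light cone.
\end{theorem}

Here $\dim$ applied to a topological space means covering dimension. We use the following facts about separable metric spaces (see \cite{HW}):
\begin{enumerate}
\item a subset of $\Rb^r$ has dimension $r$ if and only if it has non-empty interior;
\item a countable union of compact sets of dimension at most $k$ has dimension at most $k$.
\end{enumerate}
By (2), a $\sigma$-compact space has dimension at most $k$ if it locally admits continuous injections into spaces of dimension at most $k$.

We may assume that $\Lambda\neq\emptyset$. Let $Z=X\setminus\Omega_\Gamma$. By Theorem~\ref{thm:klp}, each $x\in Z$ lies in a unique $\theta(x)\in\Lambda$. The map $x\mapsto\theta(x)$ is continuous because $\Lambda$ is compact.

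\begin{lemma}\label{lem:dim}
With the notation above, $\dim\Lambda<r$.
\end{lemma}

\begin{proof}
Fix $\theta_0\in\Lambda$. For each fiber $A\cong\Rb^r$ of $\pi_{\theta_0}$, the map
\begin{align*}
\iota_A:\Lambda\setminus\{\theta_0\}\to A,\qquad\theta\mapsto\Pb(\theta)\cap A,
\end{align*}
is continuous, injective and proper. So it is a closed embedding.

Suppose that $\dim\Lambda\geq r$. Then the image of $\iota_A$ has interior, so $\Lambda$ has a non-empty open subset homeomorphic to $\Rb^r$. A non-elementary hyperbolic group acts minimally on its boundary, so $\Lambda$ is a closed $r$-manifold. By invariance of domain, every map $\iota_A$ is open, and hence onto. Therefore $Z=X$.

Now $x\mapsto\theta(x)$ is defined on all of $X_{\theta_0}$ and satisfies the hypotheses of Theorem~\ref{thm:obstruction}. For any $x_0\in X_{\theta_0}$, the set $\{x:x_0\subset\theta(x)\}=\Pb(\theta(x_0))$ is compact. So $(\Kb,p,m)$ is exceptional, which is a contradiction.
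\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $W$ be isotropic of dimension $m-1$, and let $Y=\Cc(W)\setminus\Pb(W)$. By Lemma~\ref{lem:cones}(2), $Y$ is an $r$-manifold which is dense in $\Cc(W)$. So it suffices to show that $\dim(Z\cap Y)<r$. For $0\leq j\leq m-1$ let
\begin{align*}
Z_j=\{x\in Z\cap Y:\dim_{\Kb}(\theta(x)\cap W)=j\}.
\end{align*}
These sets are locally closed in $X$, hence $\sigma$-compact, and they cover $Z\cap Y$. For $x\in Z_j$ we have $W\cap\theta(x)^\perp=W\cap\theta(x)$, and so
\begin{align*}
\dim_{\Kb}(\theta(x)\cap W^\perp)=j+1.
\end{align*}

For $j=0$ this shows that $x\mapsto\theta(x)$ is injective on $Z_0$. Thus $\dim Z_0<r$ by Lemma~\ref{lem:dim}.

Now let $j\geq1$ and $x_1\in Z_j$. Choose a subspace $W'\subset W$ of dimension $m-j$ which meets $\theta(x_1)$ in a line, and a linear map $q:V\to\Kb^{j+1}$ which is injective on $\theta(x_1)\cap W^\perp$. Both properties persist when $x_1$ is replaced by a nearby point $x\in Z_j$. The line $W'\cap\theta(x)$ determines $\theta(x)$, because distinct elements of $\Lambda$ are transverse. So
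\begin{align*}
x\longmapsto\big(W'\cap\theta(x),\,q(x)\big)\in\Pb(W')\times\Kb\Pb^j
\end{align*}
is a continuous injection on a neighborhood of $x_1$ in $Z_j$. By \eqref{eq:r}, it follows that $\dim Z_j\leq d(m-1)<r$. Hence $\dim(Z\cap Y)<r$.
\end{proof}

\end{document}
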